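\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\dto}{\dashrightarrow}

\title{Boundedness of affine log Calabi--Yau varieties without fibrations}
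\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14J45, 14E30, 14R25}
\keywords{Affine log Calabi--Yau variety, Fano compactification, fibration, boundedness.}

\begin{document}

\begin{abstract}
We prove that an affine log Calabi--Yau variety either fibers over an affine variety with log Calabi--Yau fibers of smaller positive dimension, or belongs to a bounded family depending only on its dimension. Consequently, every affine log Calabi--Yau variety has a fibration whose general fiber is bounded. For the varieties without fibrations, we also factor every isomorphism into isomorphisms of bounded degree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec: intro}

The ground field in this introduction is $\bC$.

An \emph{affine log Calabi--Yau variety} is an affine variety $U$ of positive dimension with klt singularities which can be written as $X\setminus B$, where $(X,B)$ is a projective lc pair, $B$ is reduced, and $K_X+B\sim_\bQ 0$. Algebraic tori, complements of smooth anticanonical divisors in Fano manifolds, and cubic surfaces of Markov type are examples. Such varieties are central to mirror symmetry and to the geometry of cluster algebras (see \cite{GHK15,HK18}).

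For compact Calabi--Yau manifolds, the boundedness problem splits into two parts. Much is known when an elliptic fibration is given (see \cite{Gro94,BDCS24}). The other part is the expectation that, apart from finitely many families, a fibration always exists (see \cite{HT19} for evidence in dimension three). We study the affine counterpart of this second part.

By a \emph{Calabi--Yau fibration} of $U$, we mean a dominant morphism $U\to Z$ to an affine variety whose generic fiber is an affine log Calabi--Yau variety. In particular, $\dim Z<\dim U$. We call $U$ \emph{fibered} if it has such a fibration with $\dim Z>0$. Affine log Calabi--Yau varieties are unbounded in every dimension $n\geq 2$, but the evident examples are fibered (see Remark \ref{rem: fibered}). This leads to the following problem.

\begin{question}\label{que: main}
Do the affine log Calabi--Yau varieties of a fixed dimension which are not fibered form a bounded family?
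\end{question}

We answer it affirmatively in every dimension. No hypothesis on the index, the volume or the dual complex is needed.

\begin{theorem}\label{thm: bounded}
For each $n\geq 2$, there exist positive integers $I$ and $d$ with the following property. If $U$ is an affine log Calabi--Yau variety of dimension $n$ which is not fibered, then $U=Y\setminus E$, where
\begin{enumerate}
\item $Y$ is a Fano variety with $\frac1I$-lc singularities,
\item $E$ is a prime divisor, $(Y,E)$ is lc and $K_Y+E\sim_\bQ 0$, and
\item every lc place of $(Y,E)$ has log discrepancy at least $1$ with respect to $Y$.
\end{enumerate}
Moreover, $U$ is isomorphic to a closed subvariety of $\bA^d$ of degree at most $d$.
\end{theorem}

Hence these varieties have finitely many topological types, and an affine log Calabi--Yau variety is fibered as soon as one of its Betti numbers is large compared with its dimension. If $K_X+B\sim0$, then all log discrepancies of $(Y,E)$ are integers, and (3) shows that $Y$ has canonical singularities.

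The theorem holds over any field of characteristic zero. Applying it to generic fibers, we obtain a statement about all affine log Calabi--Yau varieties.

\begin{theorem}\label{thm: fibers}
For each $n\geq1$, there exists $d$ such that every affine log Calabi--Yau variety of dimension $n$ has a Calabi--Yau fibration, possibly over a point, whose general fiber is isomorphic to a closed subvariety of $\bA^d$ of degree at most $d$.
\end{theorem}

The main step is a criterion for the existence of fibrations. The lc places of $(X,B)$ depend only on $U$ (see Lemma \ref{lem: models}), and we call them the \emph{lc places of $U$}.

\begin{theorem}\label{thm: criterion}
An affine log Calabi--Yau variety $U$ of dimension at least $2$ is fibered if and only if some non-constant regular function on $U$ has no pole along some lc place of $U$.
\end{theorem}

When $U$ is not fibered, it follows that \emph{every} lc place is the boundary of a Fano compactification of $U$. These compactifications can be unbounded even for a single $U$ (see Remark \ref{rem: example}). We obtain a bounded one by choosing the lc place of smallest log discrepancy on an arbitrary Fano compactification.

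A compactification as in Theorem \ref{thm: bounded} will be called \emph{distinguished}. There may be infinitely many of them, and the next result relates any two. For $f\in\mO(U)\setminus\{0\}$, let $\deg_Y f$ be the order of the pole of $f$ along the boundary of $Y$.

\begin{theorem}\label{thm: chain}
For each $n\geq2$, there exists $c$ with the following property. Let $U$ be an affine log Calabi--Yau variety of dimension $n$ which is not fibered. Any two distinguished compactifications $Y,Y'$ of $U$ are joined by a sequence $Y=Y_0,Y_1,\ldots,Y_l=Y'$ of distinguished compactifications such that
\[
c^{-1}\deg_{Y_i}f\leq \deg_{Y_{i+1}}f\leq c\deg_{Y_i}f
\]
for all $i$ and all $f\in\mO(U)\setminus\{0\}$.
\end{theorem}

Thus an isomorphism between two varieties as in Theorem \ref{thm: bounded} is a composition of isomorphisms of bounded degree between members of one bounded family. We do not prove that $\Aut(U)$ is finitely generated (see Question \ref{que: finite}), and our method says nothing about the compact problem.

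The closest earlier work known to us is Mandel's classification of log Calabi--Yau surfaces with maximal boundary \cite{Man19}. In higher dimensions, Hacon and Xu \cite{HX15} bounded klt Calabi--Yau pairs of Fano type with coefficients in a DCC set. Toric pairs show that this fails for lc pairs, and our problem is to bound the open part after changing the compactification. Compactifications of Fano type are a standard tool for affine log Calabi--Yau varieties (see for instance \cite{Liu26}), and we claim no novelty for Lemmas \ref{lem: models} and \ref{lem: Fano}. All uniform constants come from Birkar's theorems \cite{Bir19,Bir21}. Our choice of an lc place is analogous to the choice of a shortest vector in a lattice. The proof of Theorem \ref{thm: chain} moves along a segment of polarizations, as in the Sarkisov program \cite{HM13}.

The paper is organized as follows. Section \ref{sec: pre} fixes notation and states the results that we quote. Section \ref{sec: compactifications} constructs Fano compactifications. Theorem \ref{thm: criterion} is proved in Section \ref{sec: fibrations}, and Theorems \ref{thm: bounded} and \ref{thm: fibers} in Section \ref{sec: bounded}. Section \ref{sec: iso} contains the proof of Theorem \ref{thm: chain} and two examples.

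\section{Preliminaries}\label{sec: pre}

Because we pass to generic fibers, we allow an arbitrary ground field $k$ of characteristic zero from now on. The definitions in Section \ref{sec: intro} make sense over $k$. We prove Theorems \ref{thm: bounded}, \ref{thm: criterion} and \ref{thm: chain} over $k$, with constants independent of $k$.

Varieties are geometrically integral, while prime divisors are only required to be integral. In particular, a non-constant rational function is transcendental over $k$. We identify a prime divisor $G$ over a variety with its valuation $\ord_G$. For a $\bQ$-divisor $N$ on a normal variety $X$, we regard
\[
H^0(X,N)=\{s\in k(X)^*\mid \dv(s)+N\geq0\}\cup\{0\}
\]
as a space of rational functions.

Singularities of pairs are defined as in \cite{KM98,Kol13}. We write $a(G,X,B)$ for the \emph{log} discrepancy, and omit $B$ when it is zero. An lc place is a divisor of log discrepancy $0$. A pair is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$. Log discrepancies do not change on passing to $\bar k$. Nor do they change on passing to the generic fiber of a fibration, for the divisors that dominate the base. A $\bQ$-factorial projective variety $X$ is of Fano type if there is a klt pair $(X,\Delta)$ with $\Delta$ big and $K_X+\Delta\sim_\bQ0$.

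We use the following consequences of the minimal model program. Over a non-closed field, they are obtained by running the program equivariantly for the Galois group (see \cite[\S 2.2]{KM98} and \cite{Pro21}).

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Let $(X,B)$ be a projective lc pair, and fix finitely many lc places. There is a projective birational morphism $\pi\colon X'\to X$ such that $X'$ is $\bQ$-factorial, the given places are divisors on $X'$, every $\pi$-exceptional divisor is an lc place, and the crepant pullback $(X',B')$ is dlt (see \cite[\S 1.4]{Kol13}). If two components of $\lfloor B'\rfloor$ meet, then each component of their intersection is an lc center of codimension $2$, and $(X',B')$ has simple normal crossings at its generic point (see \cite[Theorem 4.16]{Kol13}).

\item\label{M2} A $\bQ$-factorial variety $X$ of Fano type is a Mori dream space (see \cite[Corollary 1.3.2]{BCHM10}). Thus numerical and $\bQ$-linear equivalence agree, and the effective cone is rational polyhedral. If $N$ is a $\bQ$-divisor with $\kappa(N)\geq0$, then an $N$-MMP $X\dto X'$ ends with a $\bQ$-factorial variety on which the transform $N'$ of $N$ is semi-ample. For sufficiently divisible $m$, we have $H^0(X,mN)=H^0(X',mN')$, and each contracted divisor lies in the fixed part of $|mN|$.
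\end{enumerate}

We also need three theorems of Birkar, which we state in the form to be used. They are applied over $\bar k$. Their constants do not depend on the field, by the Lefschetz principle.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} There exists $I=I(n)\geq2$ such that $I(K_Y+B)\sim0$ whenever $Y$ is a klt Fano variety of dimension $n$, $B$ is reduced, $(Y,B)$ is lc and $K_Y+B\sim_\bQ0$. Indeed, \cite[Theorem 1.7]{Bir19} gives an $I$-complement $B^+\geq B$, and $B^+\equiv B$ forces $B^+=B$.

\item\label{B2} Given $n$ and $\epsilon>0$, there exist $r$ and $v$ such that $-rK_Y$ is very ample and $(-rK_Y)^n\leq v$ for every $\epsilon$-lc Fano variety $Y$ of dimension $n$ (see \cite[Theorem 1.1]{Bir21}).

\item\label{B3} Given $n$, $v$ and $\epsilon>0$, there exists $\tau>0$ with the following property. Let $(Y,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$, let $A$ be very ample with $A^n\leq v$, and let $M\geq0$ be a $\bQ$-Cartier $\bQ$-divisor. If $A-\Delta$ and $A-M$ are ample, then $(Y,\Delta+\tau M)$ is lc (see \cite[Theorem 1.8]{Bir21}).
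\end{enumerate}

\section{Fano compactifications}\label{sec: compactifications}

Let $U$ be an affine klt variety of positive dimension. A \emph{model} of $U$ is a projective lc pair $(X,B)$ with function field $k(U)$ such that $B$ is reduced, $K_X+B\sim_\bQ0$, and $X\setminus B$ has the same prime divisors as $U$. By normality, we have $\mO(X\setminus B)=\mO(U)$. An affine log Calabi--Yau variety has a model by definition, and Lemma \ref{lem: Fano} will give the converse.

\begin{lemma}\label{lem: models}
Let $(X,B)$ be a model of $U$.
\begin{enumerate}
\item The number $a(G)\coloneqq a(G,X,B)$ is independent of the model.
\item For each lc place $G$, some element of $\mO(U)$ has a pole along $G$. In particular, the center of $G$ on $X$ lies in $B$.
\item If $X$ is $\bQ$-factorial, then $B$ is big and $X$ is of Fano type.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a rational $m$-canonical form $\omega$ with $\dv(\omega)=-mB$. For every divisor $G$ over $X$, we have
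\begin{equation}\label{eq: form}
a(G,X,B)=1+\tfrac1m\ord_G\omega.
\end{equation}
The form $\omega$ has the following uniqueness property. Suppose that a non-zero rational $m$-canonical form $\omega'$ has no pole along any prime divisor of $U$, and that $\ord_G\omega'\geq-m$ for all $G$. Then $\omega'/\omega$ is regular on $X$, and so it is constant. Applying this to the form attached to another model, for a common $m$, proves (1).

The form $\omega$ has neither zeros nor poles on $U$. Hence $a(G)=a(G,U)>0$ if $G$ has a center on $U$. As $U$ is affine, a valuation without center on $U$ is negative on some regular function. This proves (2).

For (3), let $V\subset\mO(U)$ be a finite-dimensional subspace that contains $1$ and generates the algebra $\mO(U)$. It lies in $H^0(X,bB)$ for some $b$, so $B$ is big. Take a log resolution $\pi\colon W\to X$ of $(X,B)$ on which $V$ defines a morphism, and write $K_W+B_W=\pi^*(K_X+B)$. For a general $f\in V$, we have $\dv(f)=D-M$, where
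\[
M=-\sum_{G\subset W}\Bigl(\min_{h\in V\setminus\{0\}}\ord_Gh\Bigr)G\geq0
\]
and $D$ is a general member of a big and base-point free linear system. The divisor $\pi_*M$ is supported on $B$. By (2), $M$ contains every component of $B_W$ of coefficient $1$. So, for small rational $\epsilon>0$, the divisor
\[
\Delta_W=B_W-\epsilon M+\epsilon D
\]
has simple normal crossing support and coefficients less than $1$, and $\Delta=\pi_*\Delta_W$ is effective and big. Since $K_W+\Delta_W\sim_\bQ0$, we have $K_X+\Delta\sim_\bQ0$ and $K_W+\Delta_W=\pi^*(K_X+\Delta)$. Therefore, $(X,\Delta)$ is klt.
\end{proof}

The modification in \ref{M1} turns a model into a model. Thus any finite set of lc places appears in the boundary of a $\bQ$-factorial dlt model which dominates a given model.

A \emph{Fano compactification} of $U$ is a model $(Y,B_Y)$ such that $Y\setminus B_Y=U$ and $B_Y$ is $\bQ$-Cartier and ample. In this case,
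\[
a(G,Y)=a(G)+\ord_G B_Y
\]
for every $G$. This number is positive by Lemma \ref{lem: models} (2), so $Y$ is a klt Fano variety. For an lc place $G$, we set
\[
\delta_Y(G)\coloneqq a(G,Y)=\ord_GB_Y.
\]
If $bB_Y$ is Cartier, then $\delta_Y$ takes values in $\frac1b\bZ_{>0}$.

\begin{lemma}\label{lem: Fano}
Let $(X,B)$ be a $\bQ$-factorial model of $U$. There is a birational contraction $X\dto Y$ such that $Y$, together with the transform $B_Y$ of $B$, is a Fano compactification of $U$. In particular, an affine klt variety which has a model is an affine log Calabi--Yau variety.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: models} (3) and \ref{M2}, the big divisor $B$ has an ample model $X\dto Y$, which is a birational contraction. Then $B_Y$ is reduced and ample, and $\dv_Y(\omega)=-mB_Y$ for the form $\omega$ in \eqref{eq: form}. Hence $K_Y+B_Y\sim_\bQ0$, and $(Y,B_Y)$ has the same log discrepancies as $(X,B)$. The variety $Y\setminus B_Y$ is affine with coordinate ring
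\[
\bigcup_{j>0} H^0(Y,jB_Y)=\bigcup_{j>0} H^0(X,jB)=\mO(U),
\]
so it equals $U$. The last assertion follows by first applying \ref{M1}.
\end{proof}

By Lemma \ref{lem: Fano} and \ref{B1}, an affine log Calabi--Yau variety of dimension $n$ satisfies
\begin{equation}\label{eq: gap}
a(G)=0\quad\text{or}\quad a(G)\geq \tfrac1I
\end{equation}
for every divisor $G$, where $I=I(n)$.

\begin{lemma}\label{lem: prime}
Let $E$ be an lc place of an affine log Calabi--Yau variety $U$. If every non-constant regular function has a pole along $E$, then $U$ has a unique Fano compactification $Y_E$ with boundary $E$.
\end{lemma}

\begin{proof}
Take a $\bQ$-factorial model $(X,B)$ such that $E$ is a component of $B$. The assumption says that $H^0(X,j(B-E))=k$ for all $j>0$. Run a $(B-E)$-MMP $X\dto X'$. It contracts only components of $B-E$. It contracts all of them, because the transform of $B-E$ is effective, semi-ample and of Iitaka dimension zero. So $(X',E)$ is a $\bQ$-factorial model, and Lemma \ref{lem: Fano} gives $Y_E$. It is unique because it is the Proj of
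\[
\bigoplus_{j\geq0}\{f\in\mO(U)\mid \ord_Ef\geq-j\}.\qedhere
\]
\end{proof}

\section{Regular functions and Calabi--Yau fibrations}\label{sec: fibrations}

In this section, we prove Theorem \ref{thm: criterion}. Fix an affine log Calabi--Yau variety $U$ of dimension $n\geq2$.

Let $(X,B)$ be a $\bQ$-factorial model, and let $N$ be a $\bQ$-divisor supported on $B$ with $\kappa(N)\geq0$. We allow $N$ to have negative coefficients. By a \emph{section} of $N$, we mean a non-zero element of $H^0(X,mN)$ for some $m>0$ such that $mN$ is integral. Sections are regular functions on $U$. Let $K(N)$ be the field of quotients of two sections with the same $m$, and let $L(N)$ be the field generated over $k$ by the sections themselves. If $s$ is any section, then $L(N)$ is algebraic over $K(N)(s)$. Hence
\begin{equation}\label{eq: trdeg}
\kappa(N)=\trdeg K(N)\leq\trdeg L(N)\leq\kappa(N)+1.
\end{equation}

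The Iitaka fibration of $N$, which corresponds to $K(N)$, need not be a morphism on $U$. We use the larger field $L(N)$ instead.

\begin{lemma}\label{lem: fibration}
If $0<\trdeg L(N)<n$, then $U$ is fibered.
\end{lemma}

\begin{proof}
Run an $N$-MMP $X\dto X'$, and let $B'$ and $N'$ be the transforms of $B$ and $N$. By \eqref{eq: form}, the pair $(X',B')$ has the same log discrepancies as $(X,B)$. For sufficiently divisible $m$, a basis $s_0,\ldots,s_q$ of $H^0(X,mN)=H^0(X',mN')$ defines a contraction $X'\to Z_0$ with $k(Z_0)=K(N)$.

Let $L$ be the algebraic closure of $k(s_0,\ldots,s_q)=K(N)(s_0)$ in $k(U)$. Let $Z$ be the normalization of $\Spec k[s_0,\ldots,s_q]$ in $L$. As $U$ is normal, we obtain a dominant morphism $U\to Z$, and $\dim Z=\trdeg L(N)$. Its generic fiber $V$ is a geometrically integral affine klt variety over $L$ of positive dimension. The prime divisors of $V$ are those prime divisors of $U$ whose valuations are trivial on $L$. By Lemma \ref{lem: Fano}, it is enough to construct a model of $V$.

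Let $(X'',B'')\to(X',B')$ be a modification as in \ref{M1}. The prime divisors of $X''\setminus B''$ are the prime divisors of $U$ which are not contracted by $X\dto X'$. Suppose that a prime divisor $P$ of $U$ is contracted. Then $P$ lies in the fixed part of $|mN|$ and has coefficient zero in $N$, so $\ord_Ps_0>0$. Thus $P$ does not give a divisor on $V$. It follows that
\begin{equation}\label{eq: divisors}
\{\text{prime divisors of }V\}=\{P\subset X''\setminus B''\mid \ord_P\text{ is trivial on }L\}.
\end{equation}

Let $\Gamma\to X''$ be the normalized graph of $s_0\colon X''\dto\bP^1$. We claim that an exceptional divisor $G$ of $\Gamma\to X''$ which dominates $Z_0$ is an lc place. The fibers of $\Gamma\to X''$ have dimension at most one, so the center of $G$ has codimension two. Let $\xi$ be its generic point. Neither $s_0$ nor $s_0^{-1}$ is regular at $\xi$, so $\xi$ lies both on a zero and on a pole of $s_0$. On the other hand, $\dv_{X'}(s_0)+mN'$ is pulled back from $Z_0$, and the pullback of $N'$ to $X''$ is supported on $B''$. Hence every component of $\dv_{X''}(s_0)$ through $\xi$ is a component of $B''$. By \ref{M1}, there are regular parameters $x,y$ at $\xi$ such that
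\[
B''=\{xy=0\},\qquad s_0=u\,x^{\alpha}y^{-\beta},
\]
where $u$ is a unit and $\alpha,\beta>0$. Near $\xi$, the variety $\Gamma$ is the normalized blow-up of the ideal $(x^\alpha,y^\beta)$. Its exceptional divisor is monomial in $x$ and $y$, and so it is an lc place. This proves the claim.

Let $K_\Gamma+B_\Gamma$ be the pullback of $K_{X''}+B''$. The Stein factorization of $\Gamma\to Z_0\times\bP^1$ has a base with function field $L$. Let $\Gamma_L$ be the generic fiber over this base, and let $B_L$ be the restriction of $B_\Gamma$ to it. Every divisor on $\Gamma_L$ dominates $Z_0$. By the claim, $B_L$ is therefore reduced, and it contains all divisors on $\Gamma_L$ which are exceptional over $X''$. The pair $(\Gamma_L,B_L)$ is projective and lc, and $K_{\Gamma_L}+B_L\sim_\bQ0$. By \eqref{eq: divisors}, it is a model of $V$.
\end{proof}

By \eqref{eq: trdeg}, we can have $\trdeg L(N)=n$ even though $N$ is not big. The next lemma deals with this case.

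\begin{lemma}\label{lem: drop}
Suppose that $\kappa(N)=n-1$ and $\trdeg L(N)=n$. Then there exist a $\bQ$-factorial model $(X_1,B_1)$ and a $\bQ$-divisor $N_1$ supported on $B_1$ such that $\kappa(N_1)\geq0$ and $0<\trdeg L(N_1)<n$.
\end{lemma}

\begin{proof}
The assumptions imply that every section of $N$ is transcendental over $K(N)$.

Step 1. We find an lc place $G$ such that $\ord_G$ is non-trivial on $K(N)$.

Construct $X\dto X'\to Z_0$ and $s_0$ as at the beginning of the previous proof. The generic fiber $C$ of $X'\to Z_0$ is a normal projective curve over $K(N)$. A divisorial valuation which is trivial on $K(N)$ is a closed point of $C$, and hence a divisor on $X'$. So the set $\Sigma$ of lc places which are trivial on $K(N)$ consists of components of $B'$, and it is finite. The function $s_0$ is non-constant on $C$, and its divisor on $C$ is $-mN'|_C$. It has a zero and a pole, so $\Sigma$ has at least two elements.

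Let $(Y,B_Y)$ be a Fano compactification. Take a $\bQ$-factorial dlt model $(\tilde X,\tilde B)\to(Y,B_Y)$ whose boundary contains all elements of $\Sigma$. By Lemma \ref{lem: models} (2), $\tilde B$ is the support of the pullback of $B_Y$. As $B_Y$ is ample and $n\geq2$, both $B_Y$ and its preimage $\tilde B$ are connected. Hence two components of $\tilde B$ meet. Blowing up a component of their intersection gives an lc place $G$ which is not a divisor on $\tilde X$. In particular, $G\notin\Sigma$.

Step 2. We use $G$ to lower the Iitaka dimension.

Take a $\bQ$-factorial model $\pi\colon(X_1,B_1)\to(X,B)$ such that $G$ is a component of $B_1$. By \ref{M2}, there is a largest $\sigma\geq0$ such that $\pi^*N-\sigma G$ lies in the effective cone, and $\sigma$ is rational. Set
\[
N_1=\pi^*N-\sigma G.
\]
Then $N_1$ is supported on $B_1$ and $\kappa(N_1)\geq0$. A suitable power of each section of $N_1$ is a section of $N$. Thus sections of $N_1$ are non-constant, and $K(N_1)\subset K(N)$.

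By the maximality of $\sigma$, no member of $|mN_1|$ contains $G$. So all non-zero elements of $H^0(X_1,mN_1)$ have the same order along $G$, and $\ord_G$ is trivial on $K(N_1)$. As it is non-trivial on $K(N)$, the extension $K(N)/K(N_1)$ is not algebraic. Therefore $\kappa(N_1)\leq n-2$, and \eqref{eq: trdeg} gives $\trdeg L(N_1)\leq n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
Suppose that $f\in\mO(U)$ is non-constant and $\ord_Ef\geq0$ for an lc place $E$. Take a $\bQ$-factorial model $(X,B)$ such that $E$ is a component of $B$. We first construct a $\bQ$-divisor $N$ supported on $B$ which is not big and has a non-constant section.

If $B-E$ is not big, then we take $N=B-E$, which has $f$ as a section. If $B-E$ is big, let $\sigma$ be the largest number such that $(B-E)-\sigma E$ lies in the effective cone. By \ref{M2}, $\sigma$ is a positive rational number, and $N=(B-E)-\sigma E$ satisfies $0\leq\kappa(N)<n$. Every section of $N$ vanishes along $E$, so it is non-constant.

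In both cases, $\trdeg L(N)>0$. If $\trdeg L(N)<n$, then Lemma \ref{lem: fibration} applies to $N$. Otherwise, $\kappa(N)=n-1$ by \eqref{eq: trdeg}, and Lemma \ref{lem: fibration} applies to the divisor $N_1$ of Lemma \ref{lem: drop}. Hence $U$ is fibered.

Conversely, let $U\to Z$ be a Calabi--Yau fibration with $\dim Z>0$ and generic fiber $V$. Divide the form $\omega$ in \eqref{eq: form} by a rational $m$-canonical form on $Z$. This gives an $m$-canonical form on $V$ which has no pole on $V$, and which has order at least $-m$ along every divisor over $V$. By the uniqueness property in the proof of Lemma \ref{lem: models}, it computes the log discrepancies of a model of $V$. So every lc place $E$ of $V$ is an lc place of $U$. Such an $E$ exists, because $V$ is affine of positive dimension. Since $\ord_E$ is trivial on $k(Z)$, a non-constant element of $\mO(Z)\subset\mO(U)$ has no pole along $E$.
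\end{proof}

\section{Boundedness}\label{sec: bounded}

\subsection{Distinguished compactifications}

Let $U$ be an affine log Calabi--Yau variety of dimension $n\geq2$ which is not fibered. By Theorem \ref{thm: criterion} and Lemma \ref{lem: prime}, the Fano compactification $Y_E$ exists for every lc place $E$. We abbreviate $\delta_{Y_E}$ to $\delta_E$.

Theorem \ref{thm: bounded} uses the following lemma only for $t=0$. The general case is needed in Section \ref{sec: iso}.

\begin{lemma}\label{lem: minimizer}
Let $(Y,B_Y)$ and $(Y',B_{Y'})$ be Fano compactifications of $U$, let $t\in[0,1]$ be rational, and set
\[
\varphi=(1-t)\delta_Y+t\delta_{Y'}.
\]
Then $\varphi$ attains its minimum on the set of lc places. If $E$ is a minimizer, then there is a $\bQ$-divisor $\Delta\geq0$ on $Y_E$ such that
\begin{enumerate}
\item $\Delta\sim_\bQ E$ and $(Y_E,\Delta)$ is $\frac1I$-lc, and
\item $a(G,Y_E,\Delta)=\varphi(G)/\varphi(E)$ for every lc place $G$ of $U$.
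\end{enumerate}
In particular, $Y_E$ is $\frac1I$-lc and $\delta_E\geq1$, so $Y_E$ is distinguished.
\end{lemma}

\begin{proof}
The values of $\varphi$ are positive rational numbers with bounded denominators, so the minimum exists. Put $\mu=\varphi(E)$.

Let $\pi\colon W\to Y_E$ be a log resolution of $(Y_E,E)$ which has morphisms $p\colon W\to Y$ and $p'\colon W\to Y'$. Write $K_W+B_W=\pi^*(K_{Y_E}+E)$. Choose a sufficiently divisible $m$ such that $m\mu\geq2$ and
\[
M=m(1-t)\,p^*B_Y+mt\,p'^*B_{Y'}
\]
is Cartier and base-point free. Then $M\geq0$, and $\ord_GM=m\varphi(G)$ for every lc place $G$. No prime divisor of $U$ is a component of $M$. Hence $\pi_*M=m\mu E$.

Let $f\in H^0(W,M)$ be general, and put $D=\dv_W(f)+M$. Then $D$ is smooth and transverse to the union of $E$ and the $\pi$-exceptional divisors. Define
\[
\Delta=E+\frac1{m\mu}\dv_{Y_E}(f)=\frac1{m\mu}\pi_*D\geq0.
\]
We have $\Delta\sim_\bQ E$ and
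\[
\pi^*(K_{Y_E}+\Delta)=K_W+\Delta_W,\qquad \Delta_W=B_W-\frac1{m\mu}M+\frac1{m\mu}D.
\]
The divisor $\Delta_W$ has simple normal crossing support. We bound its coefficients. A component of $D$ has coefficient $\frac1{m\mu}\leq\frac12$. An lc place $G\subset W$ has coefficient $1-\varphi(G)/\mu$, which is at most $0$ by the choice of $E$. Any other prime divisor $G\subset W$ has coefficient at most $1-a(G)$, which is at most $1-\frac1I$ by \eqref{eq: gap}. As $I\geq2$, all coefficients are at most $1-\frac1I$. This proves (1).

The center on $W$ of an arbitrary lc place $G$ is a stratum of $B_W$, so it is not contained in $D$. Thus $\ord_Gf=-m\varphi(G)$, and
\[
a(G,Y_E,\Delta)=a(G)-\frac{\ord_Gf}{m\mu}=\frac{\varphi(G)}\mu.
\]
This proves (2). The last assertion follows from $a(G,Y_E)\geq a(G,Y_E,\Delta)$, which holds for every divisor $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bounded}]
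Let $I$ be as in \ref{B1}. By Lemma \ref{lem: Fano}, $U$ has a Fano compactification. Applying Lemma \ref{lem: minimizer} to it with $t=0$, we obtain a compactification $(Y_E,E)$ satisfying (1), (2) and (3).

By \ref{B1} and \ref{B2}, there exist $r\geq2$ and $v$, depending only on $n$, such that
\begin{equation}\label{eq: very ample}
rE\text{ is very ample},\qquad (rE)^n\leq v.
\end{equation}
This holds for every distinguished compactification. It holds over $k$ because it holds over $\bar k$. The system $|rE|$ embeds $Y_E$ as a non-degenerate subvariety of degree at most $v$. The ambient projective space therefore has dimension less than $v+n$. Since $rE$ is a hyperplane section, $U$ is a closed subvariety of the complementary affine space. We may take $d=v+n$.
\end{proof}

\subsection{Fibrations with bounded fibers}

\begin{proof}[Proof of Theorem \ref{thm: fibers}]
Let $U$ be an affine log Calabi--Yau variety of dimension $n$ over $\bC$. The morphism to a point is a Calabi--Yau fibration. Choose a Calabi--Yau fibration $U\to Z$ for which $\dim Z$ is maximal. Put $L=\bC(Z)$, and let $V$ be the generic fiber.

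We claim that $V$ is not fibered over $L$. Suppose that $V\to S$ is a Calabi--Yau fibration with $\dim S>0$. Let $h_1,\ldots,h_q$ generate the $L$-algebra
\[
\mO(S)\subset\mO(V)=\mO(U)\otimes_{\mO(Z)}L.
\]
After multiplying them by a non-zero element of $\mO(Z)$, we may assume that they lie in $\mO(U)$. Then $U\to\Spec\mO(Z)[h_1,\ldots,h_q]$ has the same generic fiber as $V\to S$, and its base has dimension $\dim Z+\dim S$. This contradicts the maximality of $\dim Z$.

If $\dim V\geq2$, then Theorem \ref{thm: bounded} over $L$ embeds $V$ in $\bA^d_L$ as a closed subvariety of degree at most $d$, where $d$ can be chosen to depend only on $n$. If $\dim V=1$, then $V$ is the complement of a reduced divisor of degree $2$ in a curve of genus zero, so it is a conic in $\bA^2_L$. In either case, the embedding extends over a non-empty open subset of $Z$. This gives the assertion for general fibers.
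\end{proof}

\section{Isomorphisms of bounded degree}\label{sec: iso}

\begin{proof}[Proof of Theorem \ref{thm: chain}]
Write $Y=Y_E$ and $Y'=Y_{E'}$. For $t\in[0,1]$, set
\[
\varphi_t=(1-t)\delta_E+t\delta_{E'}.
\]
We have $\delta_E(E)=1$ and $\delta_E\geq1$, so $E$ minimizes $\varphi_0$. Similarly, $E'$ minimizes $\varphi_1$.

The points $(\delta_E(G),\delta_{E'}(G))$, where $G$ runs over the lc places, lie in $(\frac1b\bZ_{>0})^2$ for some $b$. Only finitely many of them are minimal for the product order. Hence $t\mapsto\min_G\varphi_t(G)$ is the minimum of finitely many affine functions with rational coefficients. Following its affine pieces, we obtain lc places
\[
E=E_0,\ E_1,\ \ldots,\ E_l=E'
\]
such that, for each $i$, both $E_i$ and $E_{i+1}$ minimize $\varphi_{t_i}$ for some rational $t_i$. By Lemma \ref{lem: minimizer}, each $Y_i\coloneqq Y_{E_i}$ is distinguished.

Let $\Delta$ be the divisor on $Y_i$ given by Lemma \ref{lem: minimizer} for $\varphi_{t_i}$. Then $(Y_i,\Delta)$ is $\frac1I$-lc, $\Delta\sim_\bQ E_i$, and $a(E_{i+1},Y_i,\Delta)=1$. By \eqref{eq: very ample}, we can apply \ref{B3} with $A=rE_i$ and $M=E_i$. So $(Y_i,\Delta+\tau E_i)$ is lc for a number $\tau>0$ depending only on $n$. Evaluating the log discrepancy of $E_{i+1}$ gives
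\[
1-\tau\,\delta_{E_i}(E_{i+1})\geq0.
\]
For $f\in\mO(U)\setminus\{0\}$, the $\bQ$-Cartier divisor $\dv(f)+(\deg_{Y_i}f)E_i$ on $Y_i$ is effective. Taking its order along $E_{i+1}$, we obtain
\[
\deg_{Y_{i+1}}f\leq\delta_{E_i}(E_{i+1})\deg_{Y_i}f\leq\tau^{-1}\deg_{Y_i}f.
\]
The same argument applies with $E_i$ and $E_{i+1}$ exchanged. Therefore, we may take $c=\tau^{-1}$.
\end{proof}

To pass from Theorem \ref{thm: chain} to generators of the group $\Aut(U)$, one needs to control the intermediate compactifications. We do not know the answer to the following question.

\begin{question}\label{que: finite}
Let $U$ be an affine log Calabi--Yau variety which is not fibered. Does $\Aut(U)$ have finitely many orbits on the set of distinguished compactifications of $U$?
\end{question}

We end with two examples over $\bC$.

\begin{remark}\label{rem: fibered}
Fibered varieties must be excluded from Theorem \ref{thm: bounded}. Let $x,z$ be coordinates on $\bP^1\times\bP^1$. Blow up the $j$ points given by $x=0$ and $z^j=1$, and remove the strict transform of the toric boundary. The result is the smooth affine log Calabi--Yau surface
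\[
S_j=\{xy=z^j-1\}\subset\bA^2\times\bG_m,
\]
which is fibered by $z$. It is the disjoint union of $\bG_m^2$ and $j$ affine lines, so its Euler characteristic is $j$. Hence, for every $n\geq2$, the varieties $S_j\times\bG_m^{n-2}$ have unbounded Betti numbers.
\end{remark}

\begin{remark}\label{rem: example}
The choice of $E$ in Lemma \ref{lem: minimizer} is essential. Let $\zeta$ be a primitive fifth root of unity, and let $T$ be the four-dimensional torus with cocharacter lattice $\bZ[\zeta]$. Multiplication by $\zeta$ gives an action of $\mu_5$ on $T$ with finitely many fixed points. Set $U=T/\mu_5$.

For a primitive vector $w\in\bZ[\zeta]$, the five vectors $\zeta^iw$ sum to zero and generate a sublattice of index $\Nm(w)$. They are the ray generators of a toric Fano variety $X_w$. This variety is a quotient of $\bP^4$ by a group of order $\Nm(w)$ acting freely in codimension one. The group $\mu_5$ acts on $X_w$ freely in codimension one and permutes the five boundary components. So $Y_w=X_w/\mu_5$ is a Fano compactification of $U$ with prime boundary, and
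\[
(-K_{Y_w})^4=\frac{125}{\Nm(w)}.
\]
The lc places of $U$ are induced by the toric valuations of $T$, so they are the boundaries of the varieties $Y_w$. A regular function on $U$ with no pole along one of them is regular on some $Y_w$, and hence constant. By Theorem \ref{thm: criterion}, $U$ is not fibered.

Taking $w=j-\zeta$ with $j\to\infty$, we see that the varieties $Y_w$ are unbounded. On the other hand, suppose that $w$ is a unit. Then $X_w\simeq\bP^4$. As $\mu_5$ acts freely on the primitive vectors, the quotient map is unramified along every toric valuation. It follows that $\delta_{Y_w}\geq1$, so $Y_w$ is distinguished. The unit $1+\zeta$ has infinite order. Thus $U$ has infinitely many distinguished compactifications and an infinite automorphism group.
\end{remark}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10}
C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

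\bibitem[BDCS24]{BDCS24}
C. Birkar, G. Di Cerbo, and R. Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. \textbf{128} (2024).

\bibitem[Bir19]{Bir19}
C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) \textbf{190} (2019), 345--463.

\bibitem[Bir21]{Bir21}
C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021), 347--405.

\bibitem[GHK15]{GHK15}
M. Gross, P. Hacking, and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem[Gro94]{Gro94}
M. Gross, \emph{A finiteness theorem for elliptic Calabi--Yau threefolds}, Duke Math. J. \textbf{74} (1994), 271--299.

\bibitem[HK18]{HK18}
P. Hacking and S. Keel, \emph{Mirror symmetry and cluster algebras}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018, Vol. II, World Scientific, 2018.

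\bibitem[HM13]{HM13}
C. D. Hacon and J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. \textbf{22} (2013), 389--405.

\bibitem[HT19]{HT19}
Y.-C. Huang and W. Taylor, \emph{On the prevalence of elliptic and genus one fibrations in toric hypersurface Calabi--Yau manifolds}, J. High Energy Phys. (2019), no. 3, 014.

\bibitem[HX15]{HX15}
C. D. Hacon and C. Xu, \emph{Boundedness of log Calabi--Yau pairs of Fano type}, Math. Res. Lett. \textbf{22} (2015), 1699--1716.

\bibitem[KM98]{KM98}
J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol. 134, Cambridge University Press, 1998.

\bibitem[Kol13]{Kol13}
J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics, vol. 200, Cambridge University Press, 2013.

\bibitem[Liu26]{Liu26}
Y. Liu, \emph{Special valuations and automorphisms of affine log Calabi--Yau varieties}, arXiv:2609.22737 (2026).

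\bibitem[Man19]{Man19}
T. Mandel, \emph{Classification of rank 2 cluster varieties}, SIGMA \textbf{15} (2019), 042.

\bibitem[Pro21]{Pro21}
Yu. G. Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys \textbf{76} (2021), 461--542.

\end{thebibliography}

\end{document}
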